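\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
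\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[3D gravity waves with non-localized data]{Global regularity for the 3D gravity water waves equations with non-localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider irrotational gravity waves on the surface of an infinitely deep three-dimensional fluid.
We prove that initial data which are $\eps$-small in a Sobolev space of high order generate global solutions that scatter, with no assumption on weights, vector fields or integrability.
For such data, only almost global existence was known.
The proof uses the absence of three-wave resonances, through a Laplace representation of the inverse phase, to obtain cubic estimates whose constants do not depend on the Lebesgue exponents.
This converts the logarithmic failure in time of the endpoint Strichartz estimate into a loss of $O(\eps^2)$ derivatives over the whole evolution.
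\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

In deep water, surface gravity waves travel at a speed that depends on their length.
A localized disturbance therefore spreads out and decays, and this is the mechanism behind the known constructions of small global solutions.
The open sea, however, consists of wave trains that originate far from one another and may refocus at arbitrarily late times.
It is natural to ask whether smallness alone is enough to rule out singularities.

We describe the fluid by the gravity water waves system \cite{Zak,CS}
\begin{equation}\label{eq:WW}\tag{WW}
\begin{cases}
\de_t\eta=G(\eta)\psi,\\[2pt]
\de_t\psi=-\eta-\dfrac12|\nabla\psi|^2+\dfrac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.
\end{cases}
\end{equation}
The fluid fills $\{(x,x_3)\in\R^2\times\R:x_3<\eta(t,x)\}$, gravity is normalized to one, and $\psi$ is the trace of the harmonic velocity potential $\phi$.
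The Dirichlet--Neumann operator is $G(\eta)\psi=(\de_3\phi-\nabla\eta\cdot\nabla\phi)|_{x_3=\eta}$.
In terms of
\[
u:=\eta+\I\Lambda\psi,\qquad \Lambda:=|D|^{\frac12},
\]
the system takes the form
\begin{equation}\label{eq:u}
(\de_t+\I\Lambda)u=N(u),
\end{equation}
where $N$ is at least quadratic.

Our main results show that the rest state is globally stable for perturbations that are only assumed to be small in a Sobolev space.

\begin{theorem}\label{thm:global}
There exists $s_0$ such that, for every integer $s\ge s_0$, there are constants $\eps_0,C>0$ with the following property.
If
\begin{equation}\label{eq:data}
\norm{u(0)}_{H^s(\R^2)}=\eps\le\eps_0,
\end{equation}
then \eqref{eq:WW} has a unique global solution $u\in\cC(\R;H^{s-1})$, and
\[
\sup_{t\in\R}\norm{u(t)}_{H^{s-2}}\le C\eps.
\]
\end{theorem}

These solutions also disperse like linear waves.
We call $(q,r)$ a \emph{Strichartz pair} if $\frac1q+\frac1r=\frac12$ and $2\le r<\infty$.

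\begin{theorem}\label{thm:scatter}
Under the hypotheses of Theorem~\ref{thm:global}, for every Strichartz pair with $r\ge4$,
\[
\norm{u}_{L^q(\R;L^r)}\le C\sqrt r\,\eps.
\]
Moreover, there exist $u_{\pm\infty}\in H^{s-2}$ such that $\norm{u(t)-\e^{-\I t\Lambda}u_{\pm\infty}}_{H^{s-2}}\to0$ as $t\to\pm\infty$.
\end{theorem}

Global solutions of \eqref{eq:WW} were first constructed by Germain--Masmoudi--Shatah \cite{GMS} and by Wu \cite{Wu11}, for data that are small in weighted spaces.
The closest result to ours is due to Zheng \cite{Zheng}.
He proved global existence for data that are small with a weight $|x|^\alpha$, for any $\alpha>0$, and almost global existence in the unweighted case.
As far as we know, global existence for $\alpha=0$ had remained open.

\subsection{About the statements}
We comment on the hypotheses and on related results.

\paragraph{\itshape Absence of localization.}
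Condition \eqref{eq:data} is invariant under translations and under the linear flow.
It allows infinitely many wave packets with square-summable amplitudes and arbitrary positions, and it gives no uniform rate of pointwise decay, even for linear solutions.
Bootstrap arguments based on such a rate are therefore unavailable.

Ifrim and Tataru \cite{IT} conjectured that small non-localized data lead to global scattering solutions for cubic dispersive equations in two dimensions.
They proved this for quasilinear Schr\"odinger equations, using interaction Morawetz estimates.
The system \eqref{eq:WW} is quadratic, and becomes cubic only after a transformation that loses derivatives.
Theorems~\ref{thm:global} and~\ref{thm:scatter} show that it nevertheless behaves as conjectured.
For long but finite time results on periodic surfaces, see \cite{Zheng,IP19,FMM}.

\paragraph{\itshape Regularity.}
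We do not compute $s_0$, and the value given by our proof is large.
Most of the gap between $H^s$ and $H^{s-2}$ comes from the choice of the variable $u$.
The local theory propagates the regularity of the good unknown $v$ defined in \eqref{eq:good}, and \eqref{eq:data} gives $v(0)\in H^{s-\frac12}$.
For the dyadic pieces of this variable we prove
\begin{equation}\label{eq:loss}
\sup_t\norm{P_\lambda v(t)}_{L^2}\le C\eps\,\lambda^{-(s-\frac12)+C\eps^2},\qquad\lambda\ge1.
\end{equation}
The actual loss is thus of $O(\eps^2)$ derivatives.
We do not claim that the top norm of $v$ stays bounded.

\paragraph{\itshape Depth and vorticity.}
Infinite depth is needed in Lemma~\ref{lem:phase}, since long waves over a bottom are nearly resonant.
We only treat irrotational flows.
Localized data with small vorticity are studied in \cite{GP}.

\subsection{About the proofs}
We write $A\lesssim B$ if $A\le CB$ with a constant that may depend on $s$.
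It never depends on $\eps$, on time, on frequency parameters or on Lebesgue exponents.

In Lemma~\ref{lem:phase} we use a formula from the argument of Del Zotto, Melzi and Xiang \cite{DMX} for rotating stratified fluids.
They combine an energy bootstrap with a dispersive estimate and a normal form \cite{Shatah}, and they bound the normal form by writing
\begin{equation}\label{eq:laplace}
\frac1\Phi=\kappa\int_0^\infty\e^{-\kappa\rho\Phi}\dd\rho,\qquad\kappa=\operatorname{sign}\Phi .
\end{equation}
The three-wave phase $\Phi$ is a sum of functions of one frequency each, so the integrand is a product of Fourier multipliers.
In \cite{DMX} the dispersion relation is bounded and $|\Phi|$ is bounded below.
Neither holds for gravity waves, but we show that \eqref{eq:laplace} still applies on each dyadic block.
Division by $\Phi$ then becomes an average over translations.
Hence it preserves every H\"older-type estimate, uniformly in the exponents, and it can be applied to operators whose symbols we never compute.

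This uniformity is what we need.
The usual quartic energy inequality reads, heuristically,
\[
\frac{\dd}{\dd t}\norm{u}_{H^s}\lesssim\norm{u}_{W^{m,\infty}}^2\norm{u}_{H^s}.
\]
The pair $(2,\infty)$ is the forbidden endpoint in two dimensions (see \cite{MS} for the Schr\"odinger equation).
One only has $\int_0^T\norm u_{W^{m,\infty}}^2\dd t\lesssim\eps^2\log(2+T)$, which stops the argument at $T\sim\exp(c\eps^{-2})$.
We prove instead an inequality for each frequency $\lambda$ and each $r\ge8$, of the form
\begin{equation}\label{eq:heuristic}
\frac{\dd}{\dd t}\norm{P_\lambda v}_{L^2}\lesssim\norm u_{W^{m,r}}^2\norm{P_\lambda v}_{L^{r^*}},\qquad\frac1{r^*}:=\frac12-\frac2r.
\end{equation}
As $r^*>2$, the last factor inherits some time integrability from the low norms, at the price of a factor $\lambda^{8s/r}$.
The Strichartz constant of the first factor costs $r$.
With $r\sim\log\lambda$, the total growth is at most $\exp(C\eps^2\log\lambda)$ for all times, which is \eqref{eq:loss}.

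\begin{remark}
Several other ideas are borrowed.
Letting a Lebesgue exponent diverge against a linearly growing constant goes back to Yudovich \cite{Yud}.
Our final Gr\"onwall argument is modelled on the estimates with loss of regularity of Bahouri--Chemin \cite{BC}.
The good unknown and the symmetrization come from \cite{Lan05,AM,ABZ}.
Normal forms that do not lose derivatives were developed for water waves in \cite{AD,HIT,IP15,Zheng}.
Kernel norms for multipliers and classes of multilinear expansions related to ours appear in \cite{IP15} and \cite{BD}, respectively.
\end{remark}

\subsection{Outline of the paper}
Section~\ref{sec:linear} contains the Strichartz estimates and the bound on the inverse phase.
Section~\ref{sec:nonlinear} states the bootstrap and describes the nonlinearity.
The two norms in the bootstrap are improved in Sections~\ref{sec:strichartz} and~\ref{sec:sobolev}.
The required properties of $G(\eta)$ are proved in Appendix~\ref{app:DN}.

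\section{Linear dynamics}\label{sec:linear}

Fix a smooth radial function $0\le\varphi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$.
Set $P_{\le R}=\varphi(D/R)$ and, for $\mu\in2^{\mathbb Z}$, set $P_\mu=P_{\le\mu}-P_{\le\mu/2}$.
We write $\tau_hf=f(\cdot-h)$, $f^+=f$, $f^-=\bar f$ and $\Lambda(\xi)=|\xi|^{1/2}$.
The \emph{spectrum} of a function is the support of its Fourier transform.
We use the Besov norm
\[
\norm f_{X^{m,p}}:=\sum_{\mu}(\mu^{-\frac12}+\mu^m)\norm{P_\mu f}_{L^p}.
\]
It controls the $W^{m,p}$ norm, and Bernstein's inequality gives
\begin{equation}\label{eq:embed}
\norm f_{X^{m,p}}\lesssim\norm f_{X^{m+1,8}}\lesssim\norm f_{H^{m+2}},\qquad 8\le p\le\infty.
\end{equation}

\subsection{Linear dispersion}
We need the size of the Strichartz constant near the endpoint.

\begin{proposition}\label{prop:linear}
For every Strichartz pair with $r\ge4$,
\[
\norm{\e^{-\I t\Lambda}P_\mu f}_{L^q(\R;L^r)}\lesssim\sqrt r\,\mu^{\frac3{2q}}\norm{P_\mu f}_{L^2}.
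\]
\end{proposition}

\begin{proof}
By scaling we take $\mu=1$.
Let $\chi\in\cC_c^\infty(\R^2\setminus\{0\})$ be real and equal to $1$ for $\frac12\le|\xi|\le2$.
The Hessian of $\Lambda$ has eigenvalues $-\frac14|\xi|^{-3/2}$ and $\frac12|\xi|^{-3/2}$.
By stationary phase, the kernel of $\e^{-\I t\Lambda}\chi(D)^2$ is $O(|t|^{-1})$.
By interpolation, this operator maps $L^{r'}$ to $L^r$ with norm $O(|t|^{-\gamma})$, where $\gamma=1-\frac2r=\frac2q$.
Convolution with $|t|^{-\gamma}$ maps $L^{q'}(\R)$ to $L^q(\R)$, and by \cite{Lieb} its norm is
\[
\pi^{\gamma-\frac12}\,\frac{\Gamma(\frac{1-\gamma}2)}{\Gamma(1-\frac\gamma2)}\lesssim\Gamma(1/r)\le r.
\]
The claim follows by the $TT^*$ argument.
\end{proof}

\subsection{The inverse phase}
For $\iota_1,\iota_2\in\{\pm\}$ and $\xi_0=\xi_1+\xi_2$, let
\[
\Phi_{\iota_1\iota_2}(\xi_1,\xi_2):=\Lambda(\xi_0)-\iota_1\Lambda(\xi_1)-\iota_2\Lambda(\xi_2).
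\]
For a finite measure $K$ on $\R^2\times\R^2$, we write $\hat K(\xi_1,\xi_2)=\int\e^{-\I(y\cdot\xi_1+h\cdot\xi_2)}\dd K(y,h)$.

\begin{lemma}\label{lem:phase}
There is a dyadic constant $0<c_0\le2^{-10}$ such that the following hold.

\textup{(i)} Let $\mu\le c_0\lambda$. On the set $\{\frac\mu2\le|\xi_1|\le2\mu,\ \frac\lambda4\le|\xi_2|\le4\lambda\}$ we have $(\I\Phi_{\iota_1\iota_2})^{-1}=\hat K$, where
\[
\int(1+\lambda|h|)\dd|K|\lesssim
\begin{cases}\mu^{-1/2}&\text{if }\iota_2=+,\\ \lambda^{-1/2}&\text{if }\iota_2=-.\end{cases}
\]

\textup{(ii)} For any dyadic $\mu_0,\mu_1,\mu_2$, on the set $\{\frac{\mu_j}2\le|\xi_j|\le2\mu_j,\ j=0,1,2\}$ we have $(\I\Phi_{\iota_1\iota_2})^{-1}=\hat K$, where $\int\dd|K|\lesssim(\min_j\mu_j)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\cW$ be the Banach algebra of the functions $\hat K$, with norm $\int(1+|h|)\dd|K|$.
A function of the form $\hat k(\xi_2+t\xi_1)$ has norm $\norm{(1+|x|)k}_{L^1}$.
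A function $\hat k(\xi_1)$ has the dilation invariant norm $\norm k_{L^1}$.
Both norms are $O(\norm{\hat k}_{H^3})$.
Hence, if $\chi\in\cC_c^\infty(\R^2\setminus\{0\})$ and $\pm\Lambda\ge\beta$ on its support, then
\begin{equation}\label{eq:factor}
\norm{\chi(\xi_j)\e^{\mp\rho\Lambda(\xi_j)}}_{\cW}\lesssim_\chi(1+\rho)^3\e^{-\beta\rho},\qquad\rho\ge0,\quad j=0,1,2.
\end{equation}

To prove (i), we rescale to $\lambda=1$.
Take $\chi=1$ for $\frac18\le|\xi|\le8$, supported in $\frac1{16}\le|\xi|\le16$.
If $\iota_2=-$, then on the given set
\[
\frac1\Phi=\int_0^\infty\chi(\xi_0)\e^{-\rho\Lambda(\xi_0)}\;\chi(\xi_2)\e^{-\rho\Lambda(\xi_2)}\;\chi(\xi_1/\mu)\e^{\iota_1\rho\Lambda(\xi_1)}\dd\rho .
\]
By \eqref{eq:factor}, the right-hand side has norm $\lesssim\int_0^\infty(1+\rho)^9\e^{-\rho/2+4\rho\sqrt\mu}\dd\rho\lesssim1$.

If $\iota_2=+$, we keep the two high frequencies together.
On the given set, $\Lambda(\xi_0)-\Lambda(\xi_2)$ equals
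\[
\delta:=\chi(\xi_1/\mu)\,\xi_1\cdot\int_0^1\nabla(\chi\Lambda)(\xi_2+t\xi_1)\dd t,\qquad\norm\delta_{\cW}\le C\mu,
\]
and therefore
\[
\frac1\Phi=-\iota_1\int_0^\infty\chi(\xi_1/\mu)\e^{-\rho\Lambda(\xi_1)}\,\e^{\iota_1\rho\delta}\dd\rho .
\]
For $c_0$ small, this has norm $\lesssim\int_0^\infty(1+\rho\sqrt\mu)^3\e^{-\rho\sqrt\mu/4+C\rho\mu}\dd\rho\lesssim\mu^{-1/2}$.

We turn to (ii).
If $\min\mu_j\le c_0\max\mu_j$, the claim follows from (i) by a linear change of variables that permutes the three frequencies.
Otherwise we rescale to $\max\mu_j=1$, which leaves finitely many compact sets.
Since the square root is strictly subadditive, $|\Phi|\ge2c>0$ on these sets.
Choose a finite smooth partition of unity $\{\chi_l\}$ on the relevant annulus, such that $\Lambda$ oscillates by at most $c/3$ on each support.
Consider a product $\chi_{l_0}(\xi_0)\chi_{l_1}(\xi_1)\chi_{l_2}(\xi_2)$ that is nonzero at some point of the set, and let $\kappa$ be the sign of $\Phi$ at that point.
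After multiplication by this product, the integrand of \eqref{eq:laplace} splits into three factors as in \eqref{eq:factor}, with $\beta_0+\beta_1+\beta_2\ge c$.
The integral thus converges in $\cW$, and we sum over the partition.
\end{proof}

\section{Nonlinear dynamics}\label{sec:nonlinear}

Because of the symmetry $u(t)\mapsto\bar u(-t)$, we only consider $t\ge0$. We also assume $\eps>0$.

\subsection{Blow-up criterion}
The vertical and horizontal velocities at the surface, and the Taylor coefficient, are
\[
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta,\qquad a=1+\de_tB+V\cdot\nabla B.
\]
The good unknown is
\begin{equation}\label{eq:good}
v:=u-\I\Lambda T_B\eta,\qquad T_B\eta:=\sum_{\nu\ge1}(P_{\le\nu/16}B)\,P_\nu\eta .
\end{equation}
Since $\Re v=\Re u=\eta$, as long as $\norm B_{L^\infty}\le1$ we have
\begin{equation}\label{eq:uv}
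\norm v_{H^{\sigma-1/2}}\lesssim_\sigma\norm u_{H^\sigma},\qquad\norm u_{H^{\sigma-1/2}}\lesssim_\sigma\norm v_{H^\sigma}.
\end{equation}
We use the following standard form of the local theory \cite{Wu99,Lan13,ABZ}.
The continuation criterion comes from the tame energy estimates of \cite{ABZ}; see also \cite{dP}.

\begin{proposition}\label{prop:local}
There is $\delta_0>0$ with the following property.
If $s\ge12$, $u(0)\in H^s$ and $\norm{u(0)}_{H^{10}}\le\delta_0$, then \eqref{eq:WW} has a unique maximal solution $u\in\cC([0,T^*);H^{s-1})$, and $v\in\cC([0,T^*);H^{s-1/2})$.
If $T^*<\infty$, then $\sup_{t<T^*}\norm{u(t)}_{H^{10}}>\delta_0$.
\end{proposition}

In \cite{ABZ}, the regularity of $v$ is stated equivalently as $(\eta,V,B)\in H^{s-1/2}\times H^{s-1}\times H^{s-1}$.

We also recall the structure of the linearized equation \cite{Lan05,Lan13}.
The derivative of $G(\eta)\psi$ with respect to $\eta$, in the direction $\dot\eta$, is $-G(\eta)(B\dot\eta)-\nabla\cdot(V\dot\eta)$.
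Consequently, in terms of $\dot\omega=\dot\psi-B\dot\eta$, the linearization of \eqref{eq:WW} is
\begin{equation}\label{eq:linearized}
\de_t\dot\eta+\nabla\cdot(V\dot\eta)-G(\eta)\dot\omega=0,\qquad\de_t\dot\omega+V\cdot\nabla\dot\omega+a\dot\eta=0.
\end{equation}

\subsection{Bootstrap argument}
From now on, time norms are taken on $[0,T]$, with $T<T^*$.

\begin{proposition}\label{prop:bootstrap}
Under the assumptions of Theorem~\ref{thm:global}, suppose that
\begin{equation}\label{eq:boot}
\norm u_{L^\infty H^{s-2}}+\sup_\mu\mu^{-\frac58}\norm{P_\mu u}_{L^{12/5}L^{12}}\le\eps^{\frac12}.
\end{equation}
Then
\[
\norm u_{L^\infty H^{s-3/2}}+\sup_\mu\mu^{-\frac58}\norm{P_\mu u}_{L^{12/5}L^{12}}\lesssim\eps.
\]
\end{proposition}

The proof occupies Sections~\ref{sec:strichartz} and~\ref{sec:sobolev}.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By Bernstein's inequality, $\mu^{-5/8}\norm{P_\mu u}_{L^{12}}\lesssim\norm u_{H^1}$.
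Hence the left-hand side of \eqref{eq:boot} is continuous in $T$, and it is at most $\eps$ for $T=0$.
For $\eps_0$ small, Proposition~\ref{prop:bootstrap} shows that it is $O(\eps)$ for all $T<T^*$.
Proposition~\ref{prop:local} then gives $T^*=\infty$.
\end{proof}

\subsection{On the structure of the nonlinearity}
An \emph{$n$-linear multiplier} $F_n(u_1,\dots,u_n)$ is a sum of multilinear Fourier multipliers acting on $u_1^\pm,\dots,u_n^\pm$.
We denote by $|F_n|_k$ the best constant such that
\begin{equation}\label{eq:holder}
\norm{F_n(u_1,\dots,u_n)}_{L^p}\le|F_n|_k\prod_{i=1}^n\norm{u_i}_{W^{k,p_i}}\quad\text{whenever}\quad\frac1p=\sum_{i=1}^n\frac1{p_i}\le1,
\end{equation}
with infinite exponents allowed.
Symmetrization does not increase this constant, so we take $F_n$ symmetric and write $F_n(u)=F_n(u,\dots,u)$.

\begin{definition}
A series $F(u)=\sum_{n\ge0}F_n(u)$, with $F_0$ constant, is \emph{admissible} if $|F_n|_k\le C^{n+1}$ for some $k$ and $C$ and for all $n$.
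We set $F_{\ge l}=\sum_{n\ge l}F_n$.
\end{definition}

Admissible series converge when $\norm u_{W^{k,\infty}}$ is small.
By H\"older's inequality, the class is stable under products and under composition with analytic functions.
By the Leibniz rule, it is stable under $\nabla$ after increasing $k$.
It is therefore also stable under substitution of an admissible series without constant term.

A homogeneous multiplier of degree $\frac12$ or $1$, smooth away from the origin, maps $W^{2,p}$ to $L^p$ uniformly in $p\in[1,\infty]$, as one sees by summing over dyadic blocks.
So the class is stable under $\Lambda$, and it contains $\nabla\psi=\nabla\Lambda^{-1}\Im u$.
By Lemma~\ref{lem:DN}, it contains $G(\eta)\psi$.
It follows that $B$, $V$, $N$ and $v$ are admissible.

We define the time derivative of a series by
\[
\de_tF:=\dd F(u)\big(-\I\Lambda u+N(u)\big),
\]
which agrees with the usual derivative along solutions.
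It preserves admissibility, so $a$ is admissible, with $a_0=1$.

The nonlinearity has a gain at low output frequencies.

\begin{lemma}\label{lem:null}
For every $m$ there is $m'$ such that $|P_\mu N_2|_{m'}\lesssim\mu\langle\mu\rangle^{-m}$ for all $\mu$ and, if $\norm u_{H^{m'+2}}$ is small,
\begin{equation}\label{eq:N}
\norm{N(u)}_{X^{m,p}}\lesssim\norm u_{W^{m',2p}}^2,\qquad2\le p\le\infty.
\end{equation}
\end{lemma}

\begin{proof}
The frequencies $\mu\ge1$ are covered by admissibility, so let $\mu\le1$.
We have
\[
N_2(u)=-\nabla\cdot(\eta\nabla\psi)-|D|(\eta|D|\psi)+\tfrac\I2\Lambda\big((|D|\psi)^2-|\nabla\psi|^2\big).
\]
The first two terms gain a factor $\mu$.
For the last one, set $\psi_\rho=\e^{-\rho|D|}\psi$. Then
\[
\de_\rho\big((|D|\psi_\rho)^2-|\nabla\psi_\rho|^2\big)=2\nabla\cdot(|D|\psi_\rho\nabla\psi_\rho),\qquad
\norm{(\nabla,|D|)\psi_\rho}_{L^p}\lesssim(1+\rho)^{-\frac12}\norm u_{W^{1,p}},
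\]
where the bound follows from \eqref{eq:poisson}.
We polarize the identity and integrate it over $0\le\rho\le1/\mu$.
This shows that the last term of $N_2$ gains $\mu^{3/2}\log(2/\mu)\lesssim\mu$.

Finally, we estimate $N_{\ge3}$ with two factors in $L^{2p}$ and one in $L^2$.
Bernstein's inequality gives $\norm{P_\mu N_{\ge3}(u)}_{L^p}\lesssim\mu\norm u_{W^{m',2p}}^2\norm u_{H^{m'}}$.
Summing over $\mu$ proves \eqref{eq:N}.
\end{proof}

Let $F(f,g)=\sum F_{\iota_1\iota_2}(f^{\iota_1},g^{\iota_2})$ be a symmetric bilinear multiplier.
Its \emph{normal form} $\cB_F$ is obtained by dividing the symbol of each $F_{\iota_1\iota_2}$ by $\I\Phi_{\iota_1\iota_2}$.
By Lemma~\ref{lem:phase}(ii), on a dyadic block this amounts to averaging $F_{\iota_1\iota_2}(\tau_yf^{\iota_1},\tau_hg^{\iota_2})$ against $K$.
Thus, for $\frac1p=\frac1{p_1}+\frac1{p_2}\le1$,
\begin{equation}\label{eq:BF}
\norm{P_{\mu_0}\cB_F(P_{\mu_1}f,P_{\mu_2}g)}_{L^p}\lesssim\frac{|P_{\mu_0}F|_k}{(\min_j\mu_j)^{1/2}}\norm{P_{\mu_1}f}_{W^{k,p_1}}\norm{P_{\mu_2}g}_{W^{k,p_2}}.
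\end{equation}
The sum of these pieces converges absolutely in all our applications, and \eqref{eq:u} gives
\begin{equation}\label{eq:nf}
(\de_t+\I\Lambda)\cB_F(u,u)=F(u,u)+2\cB_F(u,N(u)).
\end{equation}

\section{Bootstrap for the Strichartz norm}\label{sec:strichartz}

In this section the regularity is far below $s$, so any fixed loss of derivatives is harmless.

\begin{lemma}\label{lem:low}
Fix $m$, and let $s$ be large in terms of $m$.
Under the assumptions of Proposition~\ref{prop:bootstrap}, for every Strichartz pair with $r\ge4$,
\begin{equation}\label{eq:low}
\norm u_{L^\infty H^{m+2}}\lesssim\eps,\qquad\norm{P_\mu u}_{L^qL^r}\lesssim\sqrt r\,\eps\,\mu^{\frac3{2q}}\langle\mu\rangle^{-m-2}.
\end{equation}
In particular,
\begin{equation}\label{eq:low2}
\norm u_{L^4W^{m,4}}\lesssim\eps,\qquad\norm u_{L^qX^{m,r}}\lesssim\sqrt r\,\eps\quad\text{for }r\ge8.
\end{equation}
\end{lemma}

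\begin{proof}
Below, $m'$ and $m''$ depend only on $m$.
Interpolating the two bounds in \eqref{eq:boot}, we find, for Strichartz pairs with $r\le8$,
\begin{equation}\label{eq:interp}
\norm{P_\mu u}_{L^qL^r}\lesssim\eps^{\frac12}\mu^{\frac3{2q}}\langle\mu\rangle^{-\frac{s-2}{10}}.
\end{equation}
Note that $\frac3{2q}\ge\frac9{16}>\frac12$ when $r\ge8$, which is what the low frequencies in $X^{m,r}$ require.
In particular, \eqref{eq:low2} follows from \eqref{eq:low}.

Let $\cB=\cB_{N_2}$.
By \eqref{eq:BF} and Lemma~\ref{lem:null},
\begin{equation}\label{eq:B1}
\norm{P_\mu\cB(f,g)}_{L^p}\lesssim\mu^{\frac12}\langle\mu\rangle^{-m-4}\norm f_{X^{m',p_1}}\norm g_{X^{m',p_2}},\qquad\tfrac1p=\tfrac1{p_1}+\tfrac1{p_2}.
\end{equation}
Once the output frequency and the lower input frequency are fixed, the higher input frequency takes $O(1)$ dyadic values.
Placing the lower input in $L^\infty$, we thus also have
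\begin{equation}\label{eq:B2}
\norm{\cB(u,u)}_{H^{m+2}}\lesssim\norm u_{X^{m',\infty}}\norm u_{H^{m'}}\lesssim\eps,
\end{equation}
by \eqref{eq:embed} and \eqref{eq:boot}.

By \eqref{eq:nf}, the function $\tilde u=u-\cB(u,u)$ solves
\[
(\de_t+\I\Lambda)\tilde u=N_{\ge3}(u)-2\cB(u,N(u)).
\]
Using \eqref{eq:N}, \eqref{eq:B1} and \eqref{eq:interp}, we obtain
\begin{equation}\label{eq:cubic}
\norm{(\de_t+\I\Lambda)\tilde u}_{L^1H^{m+2}}\lesssim\norm u_{L^3W^{m'',6}}^3+\norm u_{L^{8/3}X^{m'',8}}\norm u_{L^{16/5}W^{m'',16/3}}^2\lesssim\eps^{\frac32}.
\end{equation}
Duhamel's formula, \eqref{eq:B2} and Proposition~\ref{prop:linear} now give \eqref{eq:low} with $\tilde u$ in place of $u$.

It remains to estimate $\cB(u,u)$ in $L^qL^r$.
By \eqref{eq:B1} with $p=4$ and Bernstein's inequality,
\[
\norm{P_\mu\cB(u,u)}_{L^qL^r}\lesssim\mu^{\frac2q}\langle\mu\rangle^{-m-4}\norm u_{L^{2q}X^{m',8}}^2 .
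\]
The last factor is $O(\eps)$, because $\norm u_{X^{m',8}}$ is $O(\eps^{1/2})$ in both $L^{8/3}_t$ and $L^\infty_t$.
\end{proof}

The case $r=12$ of \eqref{eq:low} is the second bound in Proposition~\ref{prop:bootstrap}.
Granting the first bound, we can also prove scattering.

\begin{proof}[Proof of Theorem~\ref{thm:scatter}]
The estimates above hold with $T=\infty$, and summing \eqref{eq:low} over $\mu$ gives the Strichartz bound.
By \eqref{eq:cubic}, $\e^{\I t\Lambda}\tilde u(t)$ converges in $L^2$.
The function $t\mapsto\norm{u(t)}_{X^{m'+1,8}}$ belongs to $L^{8/3}$.
It is Lipschitz by \eqref{eq:u} and \eqref{eq:embed}, so it tends to zero.
By \eqref{eq:B2} and \eqref{eq:embed}, $\cB(u,u)\to0$ in $L^2$.
Hence $\e^{\I t\Lambda}u(t)$ converges in $L^2$.
As it is bounded in $H^{s-3/2}$, it converges in $H^{s-2}$.
\end{proof}

\section{Bootstrap for the Sobolev norm}\label{sec:sobolev}

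For $\lambda=2^j$ with $j\ge8$, we use the nested cutoffs
\[
P=P_\lambda,\qquad\tilde P=P_{\le4\lambda}-P_{\le\lambda/8},\qquad Q=P_{\le32\lambda}-P_{\le\lambda/64}=\sum_{|l-j|\le5}P_{2^l}.
\]
The symbol of $\tilde P$ equals $1$ for $\frac\lambda4\le|\xi|\le4\lambda$.
The symbol of $Q$ equals $1$ on the annulus $\mathcal A_\lambda=\{\frac\lambda{32}\le|\xi|\le32\lambda\}$.
The next lemma is the rigorous form of \eqref{eq:heuristic}. Recall that $\frac1{r^*}=\frac12-\frac2r$.

\begin{lemma}\label{lem:key}
There is an integer $m$, independent of $s$, such that the following holds under the assumptions of Proposition~\ref{prop:bootstrap}.
For each $j\ge8$ there is $Y_j\in\cC^1([0,T];L^2)$ such that, for all $r\in[8,\infty)$,
\begin{align}
\norm{Y_j-Pv}_{L^2}&\lesssim\eps\big(\norm{Qv}_{L^2}+\lambda^{-s}\big),\label{eq:key1}\\
\frac{\dd}{\dd t}\norm{Y_j}_{L^2}&\lesssim\norm u_{X^{m,r}}^2\norm{Qv}_{L^{r^*}}+\lambda^{-s}\norm u_{X^{m,8s}}^2\norm u_{W^{s-3,(8s)^*}}.\label{eq:key2}
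\end{align}
\end{lemma}

We fix this $m$, and then fix $s_0$ according to Lemma~\ref{lem:low}.
We first complete the bootstrap, and prove Lemma~\ref{lem:key} in Sections~\ref{sec:local}--\ref{sec:normal}.

\begin{proof}[Proof of Proposition~\ref{prop:bootstrap}]
Set
\[
b(t)=\eps^{-1}\norm{u(t)}_{W^{m,4}},\qquad\alpha_r(t)=\norm{u(t)}_{X^{m,r}}^2\,b(t)^{8/r}.
\]
Since $\frac2q+\frac2r=1$, H\"older's inequality and \eqref{eq:low2} give
\begin{equation}\label{eq:alpha}
\int_0^T\alpha_r\dd t\le\norm u_{L^qX^{m,r}}^2\norm b_{L^4}^{8/r}\lesssim r\eps^2,\qquad r\ge8.
\end{equation}
Let $\theta=8/r$, so that $\frac1{r^*}=\frac{1-\theta}2+\frac\theta4$.
As $v$ is admissible, $\norm{Qv}_{L^4}\lesssim\eps b$. Therefore
\[
\norm{Qv}_{L^{r^*}}\lesssim b^\theta\lambda^{s\theta}\norm{Qv}_{L^2}^{1-\theta}(\eps\lambda^{-s})^\theta\le b^\theta\lambda^{s\theta}\big(\norm{Qv}_{L^2}+\eps\lambda^{-s}\big).
\]
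For $r\ge j$ we have $\lambda^{s\theta}\le2^{8s}$.
Similarly, since $(1-\frac1s)(s-2)>s-3$,
\[
\norm u_{W^{s-3,(8s)^*}}\lesssim\norm u_{H^{s-2}}^{1-1/s}\norm u_{L^4}^{1/s}\lesssim b^{1/s}.
\]
Thus \eqref{eq:key2} becomes
\begin{equation}\label{eq:ode}
\frac{\dd}{\dd t}\norm{Y_j}_{L^2}\lesssim\alpha_r\big(\norm{Qv}_{L^2}+\eps\lambda^{-s}\big)+\lambda^{-s}\alpha_{8s},\qquad r\ge j.
\end{equation}

These inequalities couple neighbouring frequencies, so we replace $\alpha_r$ by a coefficient that varies slowly with $j$.
Define
\[
\beta_j=\sum_{r\in2^{\mathbb N},\ r\ge8}\min\{1,j/r\}^2\alpha_r,\qquad I_j(t)=\int_0^t\beta_j\dd\tau.
\]
The dyadic $r\in[j,2j)$ satisfies $\alpha_r\le4\beta_j$.
Moreover $\beta_j\le\beta_{j+1}\le(1+1/j)^2\beta_j$.
Together with \eqref{eq:alpha}, this gives
\begin{equation}\label{eq:slow}
I_j\lesssim j\eps^2,\qquad0\le I_{j+1}-I_j\lesssim\eps^2.
\end{equation}

Let $x_j=2^{j(s-1/2)}\norm{P_{2^j}v}_{L^2}$ and $\bar x_j=\eps+\sum_{|l-j|\le5}x_l$.
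By \eqref{eq:data} and \eqref{eq:uv}, we have $x_l(0)\lesssim\eps$.
By \eqref{eq:low}, we have $x_l(t)\lesssim\eps$ for $l<8$.
Integrating \eqref{eq:ode} and using \eqref{eq:key1}, we get
\begin{equation}\label{eq:gronwall}
x_j(t)\lesssim\eps+\eps\bar x_j(t)+\int_0^t\beta_j\bar x_j\dd\tau,\qquad j\ge8.
\end{equation}
For a constant $L\ge1$, set
\[
Z=\sup_{j\ge8}\ \sup_{t\le T}\ \e^{-LI_j(t)}x_j(t),
\]
which is finite by Proposition~\ref{prop:local}.
If $L\eps^2\le1$, then \eqref{eq:slow} gives $\bar x_j\lesssim(\eps+Z)\e^{LI_j}$, with a constant independent of $L$.
Since $\int_0^t\beta_j\e^{LI_j}\dd\tau\le L^{-1}\e^{LI_j(t)}$, the bound \eqref{eq:gronwall} implies
\[
Z\le C\eps+C(\eps+L^{-1})(\eps+Z).
\]
We choose $L$ large and then $\eps_0$ small, and conclude that $Z\lesssim\eps$.
With \eqref{eq:slow}, this proves \eqref{eq:loss}.
For $\eps_0$ small it follows that $\norm v_{L^\infty H^{s-1}}\lesssim\eps$, and \eqref{eq:uv} gives $\norm u_{L^\infty H^{s-3/2}}\lesssim\eps$.
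\end{proof}

\subsection{Local operators and negligible terms}\label{sec:local}
In the rest of the section, the indices $k$, $d$ and $m$ are produced by finitely many operations that do not involve $s$.
We always take $m$ large with respect to all the other indices.
By \eqref{eq:low} and \eqref{eq:embed}, $\norm u_{X^{m,\infty}}\lesssim\eps$, so all the series below converge.

\begin{definition}
The class $\cS^d_l$ consists of the $\lambda$-dependent series $A(u)=\sum_{n\ge l}A_n(u)$ of operators of the form
\[
A_n(u)f=\int F_n^\zeta(u)\,\tau_{h_\zeta}f\dd\nu_n(\zeta).
\]
Here $\nu_n$ is a positive measure on some parameter space, the $F_n^\zeta$ are $n$-linear multipliers with $|F_n^\zeta|_k\le1$, and
\[
\int(1+\lambda|h_\zeta|)^\ell\dd\nu_n(\zeta)\le C_\ell^{n+1}\lambda^d\qquad\text{for all }\ell\ge0.
\]
The constants $k$ and $C_\ell$ are independent of $n$ and $\lambda$.
\end{definition}

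Multiplication by an admissible series belongs to $\cS^0_0$.
The multiplier $\lambda^d\chi(D/\lambda)$ belongs to $\cS^d_0$ if $\chi$ is smooth and constant outside a compact set.
By \eqref{eq:holder}, every $A\in\cS^d_l$ satisfies
\begin{equation}\label{eq:Sbound}
\norm{A(u)f}_{L^{p_0}}\lesssim\lambda^d\norm u_{W^{k,r}}^l\norm f_{L^p},\qquad\tfrac1{p_0}=\tfrac lr+\tfrac1p\le1.
\end{equation}

\begin{lemma}\label{lem:calculus}
Let $A\in\cS^d_l$ and $A'\in\cS^{d'}_{l'}$. Then
\[
AA'\in\cS^{d+d'}_{l+l'},\qquad\de_tA\in\cS^d_1,\qquad[A,A']\in\cS_1^{d+d'-1}.
\]
If $A\in\cS^0_1$, then $(1+A)^{\pm1/2}\in1+\cS^0_1$.
\end{lemma}

\begin{proof}
We have $(F\tau_h)(F'\tau_{h'})=F\,(\tau_hF')\,\tau_{h+h'}$, and the weight $1+\lambda|h|$ is submultiplicative.
This proves the claim on products, with no increase of $k$.
It also proves the last claim, because the term of degree $n$ in the binomial series is a combination of at most $2^n$ products, with coefficients bounded by $1$.
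The time derivative acts only on the functions $F_n^\zeta(u)$.
Finally,
\begin{equation}\label{eq:comm}
[F\tau_h,F'\tau_{h'}]=\big(F(\tau_hF'-F')-F'(\tau_{h'}F-F)\big)\tau_{h+h'},
\end{equation}
and $|\tau_hF_n-F_n|_{k+1}\le C^n|h|\,|F_n|_k$.
One moment of the measures therefore gives the factor $\lambda^{-1}$.
\end{proof}

Next we isolate the interactions in which at least two inputs have high frequency.

\begin{definition}
A $\lambda$-dependent series $R=\sum_{n\ge1}R_n$ is \emph{negligible} if there are $k,d,C$ and $c>0$, independent of $n$ and $\lambda$, with the following two properties.
First, $|R_n|_k\le C^{n+1}\lambda^d$.
Second, $R_n(u)=0$ and $\dd R_n(u)=0$ whenever $u\in H^\infty$ has spectrum in $\{|\xi|\le c\lambda/n\}$.
\end{definition}

\begin{lemma}\label{lem:negligible}
If $R$ is negligible, then $R_1=0$ and, for $l=2,3$ and $p_0\ge1$,
\begin{align}
\norm{R_{\ge l}(u)}_{L^{p_0}}&\lesssim\lambda^{-s-1}\norm u_{W^{s-3,p}}\norm u_{W^{m,r}}^{l-1},&\tfrac1{p_0}&=\tfrac1p+\tfrac{l-1}r,\label{eq:R1}\\
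\norm{\cB_{\tilde PR_2}(f,g)}_{L^{p_0}}&\lesssim\lambda^{-s-1}\norm f_{W^{s-3,p}}\norm g_{W^{m,r}},&\tfrac1{p_0}&=\tfrac1p+\tfrac1r.\label{eq:R2}
\end{align}
\end{lemma}

\begin{proof}
We have $R_1=\dd R_1=0$.
For $n\ge2$, split $u=u'+u''$ with $u'=P_{\le c\lambda/(2n)}u$.
By Taylor's formula,
\[
R_n(u)=n(n-1)\int_0^1(1-t)\,R_n(u'',u'',u'+tu'',\dots,u'+tu'')\dd t.
\]
For integers $\sigma\ge k$ we have $\norm{u''}_{W^{k,p}}\lesssim_\sigma(n/\lambda)^{\sigma-k}\norm u_{W^{\sigma,p}}$.
We use this with $\sigma=s-3$ in the first argument and with $\sigma=m$ in the second.
The resulting power of $\lambda$ is $d+2k+3-m-s$, which is at most $-s-1$ if $m\ge d+2k+4$.
The powers of $n$ do not affect summability, and \eqref{eq:R1} follows.

In $\tilde PR_2$, all three frequencies are $\gtrsim\lambda$.
Summing \eqref{eq:BF} gives \eqref{eq:R2}, by the same count of powers.
\end{proof}

\subsection{Symmetrization}
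We replace the operators in \eqref{eq:linearized} by local operators that agree with them on $\mathcal A_\lambda$.
Set
\[
\nabla_*=\nabla Q\in\cS^1_0,\qquad\Lambda_*=\Lambda Q+\lambda^{\frac12}(1-Q),
\]
so that $\Lambda_*^{\pm1}\in\cS_0^{\pm1/2}$.
Let $\cG\in1+\cS^0_1$ be the substitute for $\Lambda^{-1}G(\eta)\Lambda^{-1}$ given by Lemma~\ref{lem:DN}(ii).
Define
\[
z_1=Q\Re v,\qquad z_2=Q\Im v,\qquad w=a^{\frac12}z_1+\I\cG^{\frac12}z_2 .
\]
By \eqref{eq:Sbound},
\begin{equation}\label{eq:w}
\norm{w-Qv}_{L^p}\lesssim\eps\norm{Qv}_{L^p},\qquad2\le p\le\infty.
\end{equation}
We call an operator \emph{real} if it preserves real-valued functions.

\begin{lemma}\label{lem:symm}
There are a real skew-adjoint $\cV\in\cS^1_1$, a real self-adjoint $\Gamma\in\cS_1^{1/2}$, and $\cK^\pm\in\cS^0_1$ such that, with $\cH=\cV+\I\Gamma$ and $\cD=\de_t+\I\Lambda_*+\cH$,
\begin{equation}\label{eq:symm}
\cD w=\cK^+w+\cK^-\bar w+e,\qquad\tilde Pe\ \text{ is negligible}.
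\end{equation}
\end{lemma}

\begin{proof}
Define two series in $u$ by
\begin{equation}\label{eq:e12}
\begin{split}
e_1&=\de_tz_1+\nabla_*\cdot(Vz_1)-\Lambda_*\cG z_2,\\
e_2&=\de_tz_2+\Lambda_*(V\cdot\nabla_*\Lambda_*^{-1}z_2)+\Lambda_*(az_1),
\end{split}
\end{equation}
and let $e=a^{1/2}e_1+\I\cG^{1/2}e_2$.
Set $\cV f=\frac12(V\cdot\nabla_*f+\nabla_*\cdot(Vf))$ and $\cT=\cG^{1/2}\Lambda_*a^{1/2}$.

By Lemma~\ref{lem:calculus}, both transport operators in \eqref{eq:e12} lie in $\cV+\cS^0_1$.
The commutators of $\de_t+\cV$ with $a^{1/2}$ and $\cG^{1/2}$ lie in $\cS^0_1$.
Moreover $z_1=a^{-1/2}\Re w$ and $z_2=\cG^{-1/2}\Im w$.
Hence, up to operators in $\cS^0_1$ applied to $w$ and $\bar w$, the function $(\de_t+\cV)w-e$ equals
\[
\cT^*\Im w-\I\cT\Re w=-\tfrac\I2(\cT+\cT^*)w-\tfrac\I2(\cT-\cT^*)\bar w.
\]
Since $\cT-\cT^*\in\cS_1^{-1/2}$, we obtain the equation in \eqref{eq:symm} with $\Gamma=\frac12(\cT+\cT^*)-\Lambda_*$.

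It remains to check that $\tilde Pe$ is negligible.
The bound $|e_n|_k\le C^{n+1}\lambda^d$ holds by construction.
Fix $n$, and let $u$ have spectrum in $\{|\xi|\le c\lambda/n\}$ with $c=2^{-10}$.
We consider only terms of total degree at most $n$.
Every multilinear expression in $u$ then has spectrum in $\{|\xi|\le c\lambda\}$, and is annihilated by $Q$.
Thus $z_i$, $\de_tz_i$ and $e_i$ vanish at $u$, and so does $e$.

Now differentiate $e$ at $u$ in a direction $\dot u=\dot\eta+\I\Lambda\dot\psi$.
By what we just observed, the terms in which the derivative falls on a coefficient vanish.
Hence $\dd e(u)\dot u$ is given by the same formulas as $e$, with $v$ replaced by $\dd v(u)\dot u$, and with $\de_t\dot u$ given by the linearized equation.

The factors $u$ shift frequencies by at most $c\lambda$ in total.
To compute $\tilde P\dd e(u)\dot u$, we may therefore assume that $\dot u$ has spectrum in $\{\frac\lambda{16}\le|\xi|\le16\lambda\}$.
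Every intermediate expression containing $\dot u$ then has spectrum in $\mathcal A_\lambda$.
On such expressions, $Q$, $\nabla_*$, $\Lambda_*$ and $\cG$ act as $1$, $\nabla$, $\Lambda$ and $\Lambda^{-1}G(\eta)\Lambda^{-1}$.
Also, $T_fg=fg$ and $T_gf=0$ whenever $f$ has spectrum in $\{|\xi|\le c\lambda\}$ and $g$ has spectrum in $\mathcal A_\lambda$.
It follows that
\[
\dd v(u)\dot u=\dot\eta+\I\Lambda(\dot\psi-B\dot\eta),
\]
and that the same identity holds after applying $\de_t$.
So $\dd e_1(u)\dot u$ is the left-hand side of the first equation in \eqref{eq:linearized}, and $\dd e_2(u)\dot u$ is $\Lambda$ applied to that of the second.
Both vanish, because \eqref{eq:linearized} holds degree by degree by analyticity.
\end{proof}

\subsection{Normal form and proof of Lemma~\ref{lem:key}}\label{sec:normal}
Applying $P$ to \eqref{eq:symm}, we find
\begin{equation}\label{eq:Pw}
\cD Pw=A^+w+A^-\bar w+Pe,\qquad A^+=P\cK^++[\cH,P],\qquad A^-=P\cK^-.
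\end{equation}
Both $A^\pm$ belong to $\cS^0_1$.
We remove their parts of degree one, and leave the skew-adjoint operator $\cH$ untouched.

For any function $g$, let $g^\flat=P_{\le c_0\lambda}g$.
Each term of $A^\pm$ has $P$ on its left or on its right.
Hence $A^\pm_1(g^\flat)$ only involves input and output frequencies in $\{\frac\lambda4\le|\xi|\le4\lambda\}$.
Write $A_1^\pm(g)=\sum_\iota A^\pm_{1,\iota}(g^\iota)$, with $A^\pm_{1,\iota}$ complex linear, and define
\begin{equation}\label{eq:Bpm}
\cB^\pm(g)f=\sum_{\mu\le c_0\lambda}\ \sum_{\iota\in\{\pm\}}\int A^\pm_{1,\iota}(\tau_yP_\mu g^\iota)\,\tau_hf\dd K^\mu_{\iota\pm}(y,h).
\end{equation}
Here $K^\mu_{\iota\pm}$ is the measure given by Lemma~\ref{lem:phase}(i) for the phase $\Phi_{\iota\pm}$.
Then $\cB^\pm(g)=\tilde P\cB^\pm(g)=\cB^\pm(g)\tilde P$, and comparing symbols gives
\begin{equation}\label{eq:homological}
\cB^\pm(-\I\Lambda g)+\I\Lambda_*\cB^\pm(g)\mp\I\cB^\pm(g)\Lambda_*=A^\pm_1(g^\flat).
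\end{equation}

\begin{lemma}\label{lem:Bpm}
For $\frac1{p_0}=\frac1{p_1}+\frac1{p_2}\le1$,
\begin{equation}\label{eq:Bpm1}
\norm{\cB^+(g)f}_{L^{p_0}}+\lambda^{\frac12}\norm{\cB^-(g)f}_{L^{p_0}}\lesssim\norm g_{X^{k,p_1}}\norm f_{L^{p_2}}.
\end{equation}
Moreover, for $A\in\cS^1_1$ and $r\ge8$,
\begin{equation}\label{eq:Bpm2}
\norm{[A(u),\cB^\pm(u)]f}_{L^2}\lesssim\norm u_{X^{m,r}}^2\norm f_{L^{r^*}}.
\end{equation}
\end{lemma}

\begin{proof}
The term of frequency $\mu$ in \eqref{eq:Bpm} is an integral of operators $F(P_\mu g)\tau_h$, with $F$ of degree one and $|F|_k\le1$.
By Lemma~\ref{lem:phase}(i), the integral of $1+\lambda|h|$ against the corresponding measure is $O(\mu^{-1/2})$ for $\cB^+$ and $O(\lambda^{-1/2})$ for $\cB^-$.
Summing over $\mu$ gives \eqref{eq:Bpm1}.
The identity \eqref{eq:comm} needs only this first moment to gain a factor $\lambda^{-1}$, which gives \eqref{eq:Bpm2}.
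\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We abbreviate $\cB^\pm=\cB^\pm(u)$ and $W=\cK^+w+\cK^-\bar w$, and set
\[
Y^\circ=Pw-\cB^+w-\cB^-\bar w .
\]
Since $\cV$ and $\Gamma$ are real, the conjugate of \eqref{eq:symm} is $(\de_t+\cV-\I\Lambda_*-\I\Gamma)\bar w=\bar W+\bar e$.
Combining this with \eqref{eq:u}, \eqref{eq:symm}, \eqref{eq:Pw} and \eqref{eq:homological}, we obtain
\begin{equation}\label{eq:Ycirc}
\cD Y^\circ=\cE+R-\cB^+\tilde Pe-\cB^-\tilde P\bar e,
\end{equation}
where
\begin{align*}
\cE&=\sum_\pm\Big(A^\pm_{\ge2}w^\pm-\cB^\pm(N(u))w^\pm-\cB^\pm W^\pm\Big)-[\cH,\cB^+]w\\
&\qquad-\big([\cV,\cB^-]+\I\Gamma\cB^-+\I\cB^-\Gamma\big)\bar w,\\
R&=Pe+\sum_\pm A_1^\pm(u-u^\flat)w^\pm .
\end{align*}

Every term of $\cE$ is at least cubic, and none of them loses a power of $\lambda$.
For the commutators this is \eqref{eq:Bpm2}.
In the terms with $\Gamma$, the factor $\lambda^{1/2}$ is compensated by $\cB^-$, thanks to \eqref{eq:Bpm1}.
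For $\cB^\pm(N(u))$ we use \eqref{eq:Bpm1} and \eqref{eq:N} with $p=r/2$.
The other terms are bounded by \eqref{eq:Sbound} and \eqref{eq:Bpm1}.
With \eqref{eq:w}, we conclude that
\begin{equation}\label{eq:E}
\norm\cE_{L^2}\lesssim\norm u_{X^{m,r}}^2\norm{Qv}_{L^{r^*}},\qquad r\ge8.
\end{equation}

The series $R$ is negligible.
Indeed, $Pe=P\tilde Pe$, and the other terms are bilinear in $u-u^\flat$ and $w$.
Both of these vanish up to degree $n$ when $u$ has spectrum in $\{|\xi|\le c_0\lambda/n\}$.
We remove the quadratic part of $R$ by setting
\[
Y_j=Y^\circ-\cB_{\tilde PR_2}(u,u).
\]
The estimate \eqref{eq:key1} follows from \eqref{eq:w}, \eqref{eq:Bpm1}, \eqref{eq:R2} and \eqref{eq:boot}, with the coefficients placed in $L^\infty$.

Since $Y^\circ=\tilde PY^\circ$, we can apply $\tilde P$ to \eqref{eq:Ycirc} and use \eqref{eq:nf}. This gives
\begin{align*}
(\de_t+\I\Lambda+\tilde P\cH\tilde P)Y_j&=\tilde P\cE+\tilde PR_{\ge3}-\cB^+\tilde Pe-\cB^-\tilde P\bar e\\
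&\qquad-2\cB_{\tilde PR_2}(u,N(u))-\tilde P\cH\tilde P\,\cB_{\tilde PR_2}(u,u).
\end{align*}
The first term on the right is bounded by \eqref{eq:E}.
By Lemma~\ref{lem:negligible}, \eqref{eq:Bpm1}, \eqref{eq:N} and \eqref{eq:Sbound}, each of the other terms has $L^2$ norm at most
\[
C\lambda^{-s}\norm u_{X^{m,8s}}^2\norm u_{W^{s-3,(8s)^*}}.
\]
As $\I\Lambda+\tilde P\cH\tilde P$ is skew-adjoint, \eqref{eq:key2} follows.
\end{proof}

\appendix

\section{The Dirichlet--Neumann operator}\label{app:DN}

We use the following kernel bound, which follows by scaling and integration by parts.
Let $\pi$ be homogeneous of degree $d$ and smooth away from the origin, and let $\chi\in\cC_c^\infty(\R^2\setminus\{0\})$.
Then there is $c>0$ such that, for all $\rho\ge0$, $\mu>0$ and $\ell\ge0$,
\begin{equation}\label{eq:poisson}
\big\|(1+\mu|x|)^\ell\,\mathcal F^{-1}\big(\pi(\xi)\e^{-\rho|\xi|}\chi(\xi/\mu)\big)\big\|_{L^1}\lesssim_\ell\mu^d\e^{-c\rho\mu}.
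\end{equation}
We denote by $G_n(\eta)$ the term of degree $n$ in the expansion of $G(\eta)$.

\begin{lemma}\label{lem:DN}
\textup{(i)} $G(\eta)\psi$ is an admissible series in $u$.

\textup{(ii)} There is a real self-adjoint $\cG\in1+\cS^0_1$ with the following property.
If $u$ has spectrum in $\{|\xi|\le\rho\}$, and the $n\rho$-neighbourhood of the spectrum of $f$ lies in $\mathcal A_\lambda$, then $\cG_n(u)f=\Lambda^{-1}G_n(\eta)\Lambda^{-1}f$.
\end{lemma}

\begin{proof}
We flatten the fluid domain by $x_3=y+(1+y)_+\eta(x)$, for $y<0$.
The harmonic extension $\phi$ of $f$ then solves $\nabla_{x,y}\cdot((I+M)\nabla_{x,y}\phi)=0$ weakly.
Here $M=0$ for $y<-1$, while for $-1<y<0$
\[
M=\begin{bmatrix}\eta I_2&-(1+y)\nabla\eta\\[2pt]-(1+y)\nabla\eta^{T}&\dfrac{(1+y)^2|\nabla\eta|^2-\eta}{1+\eta}\end{bmatrix}.
\]
The entries of $M$ are polynomials in $y$, whose coefficients are admissible series without constant term.

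Let $Ef=\nabla_{x,y}\e^{y|D|}f$.
Let $\Pi$ be the orthogonal projection in $L^2(\R^3_-)^3$ onto the gradients of functions with zero trace.
The weak formulation reads
\[
(I+\Pi M)\nabla_{x,y}\phi=Ef,\qquad G(\eta)f=E^*(I+M)\nabla_{x,y}\phi .
\]
Since $E^*\Pi=0$ and $E^*E=|D|$, for $\norm\eta_{W^{1,\infty}}$ small we obtain
\begin{equation}\label{eq:series}
G(\eta)=|D|+\sum_{l\ge0}E^*M(-\Pi M)^lE .
\end{equation}
Only the strip $-1<y<0$ enters the sum.

The Dirichlet Green function of $|\xi|^2-\de_y^2$ is $(\e^{-|y-y'||\xi|}-\e^{-|y+y'||\xi|})/(2|\xi|)$.
Hence, for $F$ supported in the strip,
\begin{equation}\label{eq:Pi}
\Pi F(y)=(0,0,F_3(y))+\int_{-1}^0\Big(\pi_{\operatorname{sign}(y-y')}(D)\e^{-|y-y'||D|}+\pi_0(D)\e^{-|y+y'||D|}\Big)F(y')\dd y',
\end{equation}
where the matrices $\pi_\pm$ and $\pi_0$ are homogeneous of degree one and smooth away from the origin.

To prove (i), let $\Delta_1=P_{\le1}$ and $\Delta_\nu=P_\nu$ for dyadic $\nu\ge2$, and set
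\[
\norm F_{Z_p}=\sum_{\nu\ge1}\ \sup_{-1<y<0}\norm{\Delta_\nu F(y)}_{L^p}.
\]
By \eqref{eq:poisson}, the maps
\[
E\Lambda^{-1}:W^{1,p}\to Z_p,\qquad\Pi:Z_p\to Z_p,\qquad E^*:Z_p\to L^p
\]
are bounded uniformly in $p\in[1,\infty]$.
For the last two maps and $\nu\ge2$, the integration in the vertical variable absorbs the factor $\nu$.
For $\nu=1$ we sum \eqref{eq:poisson} over $\mu\le1$, using that the symbols have positive degree and that the strip has finite depth.

If $g$ depends only on $x$, the spectrum of $\Delta_\mu g\,\Delta_\nu F$ meets $O(\log2\mu)$ dyadic blocks.
Therefore
\[
\norm{gF}_{Z_p}\lesssim\norm g_{W^{1,p_1}}\norm F_{Z_{p_2}},\qquad\tfrac1p=\tfrac1{p_1}+\tfrac1{p_2}\le1.
\]
The term of degree $n$ in \eqref{eq:series} is a sum of at most $2^n$ chains, each containing at most $n$ homogeneous components of $M$.
Applying these bounds along each chain, with $\psi=\Lambda^{-1}\Im u$, proves (i) with $k=2$.

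To prove (ii), we define
\[
\cG=1+\sum_{l\ge0}(E\Lambda^{-1}Q)^*M(-\Pi QM)^lE\Lambda^{-1}Q .
\]
This operator is real and self-adjoint, because $M$ and $\Pi Q$ are.
Under the stated condition on the spectra, every factor $Q$ acts as the identity, so $\cG_n(u)f=\Lambda^{-1}G_n(\eta)\Lambda^{-1}f$.

Finally, we measure kernels in $L^1((1+\lambda|h|)^\ell\dd h)$.
By \eqref{eq:poisson}, the kernel of $E\Lambda^{-1}Q$ at depth $y$ has norm $O_\ell(\lambda^{1/2}\e^{c\lambda y})$.
By \eqref{eq:Pi}, $\Pi Q$ is the sum of a term local in $y$, of norm $O_\ell(1)$, and of an integral in $y'$ of kernels of norm $O_\ell(\lambda\e^{-c\lambda|y-y'|})$.
In each chain we move all translations to the right and integrate successively in the vertical variables.
Each factor $\Pi Q$ costs $O_\ell(1)$, and the two ends cost $O_\ell(\lambda^{1/2})$ and $O_\ell(\lambda^{-1/2})$.
Hence $\cG-1\in\cS^0_1$.
\end{proof}

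\end{document}
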